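\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\ip[2]{\langle{#1},{#2}\rangle}
\newcommand\pl{\partial}
\newcommand\dd{{\mathrm d}}
\newcommand\vep{\varepsilon}
\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\CL{\mathcal{L}}
\newcommand\bx{\mathbf{x}}
\newcommand\bz{\mathbf{z}}
\newcommand\bxi{\boldsymbol{\xi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
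\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[The sharp angle threshold for dynamical stability]{The Sharp Angle Threshold for the Dynamical Stability of Minimal Lagrangian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Tsai showed that a minimal Lagrangian in a K\"ahler--Einstein manifold of non-positive scalar curvature attracts the mean curvature flow of its $C^1$-small Hamiltonian perturbations. In complex dimension two, we replace $C^1$-smallness by $C^0$-smallness and an optimal bound on the Lagrangian angle.

More precisely, if the oscillation of the angle is bounded by a constant less than $\pi/3$, then the flow of a $C^0$-small Hamiltonian perturbation, graphical or not, is smooth for all time and converges. For every constant greater than $\pi/3$, finite time singularities occur near every minimal Lagrangian surface. The stability result holds for positive scalar curvature as well, exactly when the minimal Lagrangian is a Hamiltonian local minimizer of the volume.
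\end{abstract}

\maketitle

\section{Introduction}

\subsection{Minimal Lagrangians and the Mean Curvature Flow}

Throughout, $(M,g,J,\omega)$ is a K\"ahler--Einstein manifold of complex dimension $n$ with $\Ric_g=\kappa g$, and $L\subset M$ is a compact, connected, oriented, minimal Lagrangian. The mean curvature flow in $M$ preserves the Lagrangian condition \cite{Sm}. We ask which Lagrangians near $L$ flow smoothly for all time and converge.

Identify a neighborhood of $L$ symplectically with a neighborhood of the zero section in $T^*L$, in such a way that the fibers meet $L$ orthogonally. By Oh's formula \cite{Oh}, the second variation of the volume in the direction of the graph of $\dd u$ is
\begin{equation}\label{oh}
\int_L (\Delta u)^2-\kappa|\dd u|^2 .
\end{equation}
It is positive definite when $\kappa$ is less than the first positive eigenvalue $\lambda_1$ of $L$. Lee and Tsai proved the following dynamical counterpart.

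\begin{thm}[{\cite[Theorem 1.2]{LT}}]\label{thm_LT}
If $\kappa\leq0$ and $u_0$ is small in $C^2$, then the mean curvature flow of the graph of $\dd u_0$ exists for all time and converges smoothly to $L$.
\end{thm}

Thus the initial Lagrangian has to be $C^1$-close to $L$. The singular examples of Neves \cite{N13} show that $C^0$-closeness alone is not enough. The purpose of this paper is to locate the transition between these two results.

\subsection{The Lagrangian Angle}

Lee and Tsai extend the volume form of $L$ to an $(n,0)$-form $\Omega$ by parallel transport along the rays in the fibers of $T^*L$. An oriented Lagrangian $\Gamma$ near $L$ then has an \emph{angle} $\theta$, defined by $\Omega|_\Gamma=e^{i\theta}\dd V_\Gamma$. In a Calabi--Yau manifold this is the usual Lagrangian angle. It lifts to a real valued function when $\Gamma$ is Lagrangian isotopic to $L$, and we write $\osc\theta=\max\theta-\min\theta$.

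\begin{defn}
Let $U_\vep=\{y\in T^*L:|y|\leq\vep\}$. Denote by $\CL(\vep,\Theta)$ the set of embedded Lagrangians $\Gamma\subset U_\vep$ which are Hamiltonian isotopic to $L$ in $T^*L$ and satisfy $\osc\theta\leq\Theta$.
\end{defn}

No bound on the curvature is imposed, and $\Gamma$ need not be a graph. If it is the graph of $\dd u$, then $\theta=\tr\arctan D^2u+O(\vep)$, so the definition does not bound $D^2u$ either. The isotopy can be compressed into $U_\vep$ by scaling the fibers, and another Weinstein neighborhood changes $\theta$ by $O(\vep)$. The results below are therefore independent of that choice.

\subsection{The Threshold for Dynamical Stability}

Call $L$ a \emph{Hamiltonian local minimizer} if the graph of $\dd u$ has volume at least $\vol(L)$ for all $u$ in a $C^\infty$-neighborhood of $0$. This holds whenever $\kappa<\lambda_1$, and in particular whenever $\kappa\leq0$. Here is our main result.

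\begin{thm}\label{thm_main}
Let $n=2$.
\begin{enumerate}
\item[(i)] Suppose that $L$ is a Hamiltonian local minimizer. For every $\Theta<\pi/3$ there is $\vep>0$ such that the mean curvature flow of any $\Gamma\in\CL(\vep,\Theta)$ is smooth and embedded for all time, and converges smoothly to a minimal Lagrangian $L_\infty$. If $\kappa<\lambda_1$, then $L_\infty=L$. In general, $L_\infty$ is an exact graph which tends smoothly to $L$ as $\vep\to0$.
\item[(ii)] For every $L$, every $\Theta>\pi/3$ and every $\vep>0$, there is $\Gamma\in\CL(\vep,\Theta)$ whose mean curvature flow develops a singularity in finite time.
\end{enumerate}
\end{thm}

In a flat torus, closeness is not needed and the endpoint is included.

\begin{cor}\label{cor_torus}
Let $L$ be a Lagrangian subtorus of a flat complex $2$-torus. The flow of any Lagrangian which is Hamiltonian isotopic to $L$ and has $\osc\theta\leq\pi/3$ exists for all time and converges smoothly to $L$. This is false for any larger constant.
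\end{cor}

The softer part of the argument works in all dimensions. Say that $L$ is \emph{dynamically stable in $C^1$} if for every $\delta>0$ there is $\vep>0$ with the following property: when $\|\dd u_0\|_{C^1}<\vep$, the flow of the graph of $\dd u_0$ exists for all time, and converges smoothly to the graph of some $\dd u_\infty$ with $\|\dd u_\infty\|_{C^1}<\delta$.

\begin{thm}\label{thm_all}
For any $n$ and any $\kappa$, $L$ is dynamically stable in $C^1$ if and only if it is a Hamiltonian local minimizer.
\end{thm}

This answers the question about $\kappa>0$ at the end of \cite{LT}, and shows that the hypothesis on $L$ in Theorem \ref{thm_main}(i) is necessary. We do not determine the optimal angle for $n\geq3$, nor do we treat $\Theta=\pi/3$ in a curved surface.

Let us compare with earlier work. The theorems of Tsai--Wang \cite{TW} and Lotay--Schulze \cite{LS} concern strongly stable minimal submanifolds. Those of Li \cite{Li}, Kajigaya--Kunikawa \cite{KK} and Collins--Jacob--Lin \cite{CJL} require a smallness that depends on the curvature of the initial submanifold; the first two also cover certain perturbations when $\kappa>0$. Chau--Chen--He \cite{CCH} and Lee--Wang \cite{LW} obtain long time existence in $\BC^n$ by confining the Gauss map to a convex region, which a bound on $\theta$ does not do. In the other direction, Sz\'ekelyhidi \cite[Theorem 2]{Sz} found a Calabi--Yau surface with singular flows whose initial data are Hamiltonian isotopic to a special Lagrangian and have arbitrarily small $\osc\theta$. Hence the condition $\Gamma\subset U_\vep$ cannot be dropped in general.

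The main new ingredient is a static fact, Proposition \ref{prop_triangle}: below the threshold, \emph{no equilateral triangle in a complex line has its vertices on $\Gamma$}. This excludes every singular tangent flow, including multiple planes. We prove it by intersecting $\Gamma\times\Gamma\times\Gamma$ with a rotated copy of itself. Viewing inscribed figures as Lagrangian intersections is an idea of Greene--Lobb \cite{GL}, and bounding the index of an intersection by the angle comes from the uniqueness theorem of Thomas--Yau \cite{TY}. The extremal object is a cone made of six quadrants with angles $\pm\pi/6$. Just above the threshold, this cone lets us pass from a plane to a branched double plane, and a count of branch points then forces a singularity.

\section{Preliminaries}

The letter $c$ denotes positive constants which may change from line to line. Let $\pr:T^*L\to L$ be the projection and $\tau$ the tautological $1$-form, so that $\omega=-\dd\tau$. Normal coordinates $x$ at a point of $L$ induce canonical coordinates $z=x+iy\in\BC^n$ on $T^*L$, which we call a \emph{standard chart}. In such a chart, $(g,J,\Omega)$ is Euclidean up to $O(|z|)$.

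\subsection{The angle along the flow}

By \cite[section 2.4]{LT},
\begin{equation}\label{angle}
\bar\nabla\Omega=-i\kappa\,\tau\otimes\Omega ,\qquad H=J(\nabla\theta+\kappa\,\tau^\top),
\end{equation}
where $\tau^\top$ is the vector field on $\Gamma$ dual to $\tau|_\Gamma$. Let $P$ be the orthogonal projection onto $T\Gamma$, and $\Pi$ the one onto the parallel transport of $TL$ along normal geodesics.

\begin{lem}\label{lem_flow}
Let $\Gamma_t$, $0\leq t<T\leq1$, be a mean curvature flow of compact immersed Lagrangians with $\Gamma_0\subset U_\vep$, where $\vep$ is small.
\begin{enumerate}
\item[(a)] $\Gamma_t\subset U_{c\vep}$, and $\int_0^T\int_{\Gamma_t}|P-\Pi|^2\leq c\,\vep^2\vol(\Gamma_0)$.
\item[(b)] $|(\pl_t-\Delta)\theta|\leq c$. Hence $\max\theta$ and $-\min\theta$ increase by at most $ct$.
\item[(c)] If $\tau|_{\Gamma_0}$ is exact, so is $\tau|_{\Gamma_t}$.
\end{enumerate}
\end{lem}
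\begin{proof}
Let $\varrho$ be the squared distance to $L$. Then $\Hess\varrho=2(1-\Pi)+B$ with $|B|\leq c\sqrt\varrho$, and $|\tr(\Pi B)|\leq c\varrho$ because $L$ is minimal. Since $2\tr(P(1-\Pi))=|P-\Pi|^2$,
\[
(\pl_t-\Delta)\varrho=-\tr(P\Hess\varrho)\leq c\varrho-\tfrac12|P-\Pi|^2 .
\]
The maximum principle and integration give (a).

By \eqref{angle}, a Lagrangian variation with normal velocity $JW$ changes the angle at the rate $\operatorname{div}W-\kappa\tau(JW)$. Take $W=\nabla\theta+\kappa\tau^\top$ and use $\operatorname{div}\tau^\top=\tr(P\bar\nabla\tau)+\tau(H)$. This gives $(\pl_t-\Delta)\theta=\kappa\tr(P\bar\nabla\tau)$, and (b) follows. Finally, Cartan's formula gives $\pl_t(\tau|_{\Gamma_t})=\kappa\,\tau|_{\Gamma_t}+\dd(\theta+\tau(H))$. We only use real valued $\theta$, and then this proves (c).
\end{proof}

From now on all Lagrangians have a real valued angle. By (c), the flow of an exact Lagrangian is a Hamiltonian isotopy as long as it is embedded.

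\begin{lem}\label{lem_cal}
Let $\vep$ be small, and let $\Gamma\subset U_\vep$ be a compact immersed Lagrangian with $\deg(\pr|_\Gamma)=1$ and $\osc\theta\leq2\pi/5$. Then $\vol(\Gamma)\leq2\vol(L)$. After adding a multiple of $2\pi$ to $\theta$, we have $\min\theta\leq c\vep^2$ and $\max\theta\geq-c\vep^2$. In particular $\cos\theta\geq1/4$.
\end{lem}
\begin{proof}
By \eqref{angle}, $\dd\Omega=O(|y|)$. The homotopy formula shows that $\Omega-\pr^*\dd V_L$ is exact up to $O(|y|^2)$. Thus $\int_\Gamma e^{i\theta}\dd V=\vol(L)+O(\vep^2)\vol(\Gamma)$. The left hand side has modulus at least $\cos(\pi/5)\vol(\Gamma)$, and argument in $[\min\theta,\max\theta]$.
\end{proof}

\subsection{Monotonicity and local regularity}

Embed a compact neighborhood of $L$ isometrically in a Euclidean space, and let $\rho_{z,T}$ be the $n$-dimensional backward heat kernel centered at $(z,T)$. For $f\geq0$, Huisken's formula \cite{Hu} takes the form
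\begin{equation}\label{mono}
\frac{\dd}{\dd t}\int_{\Gamma_t}f\rho_{z,T}\leq\int_{\Gamma_t}\Big((\pl_t-\Delta)f+cf-\frac f2\Big|H+\frac{(\,\cdot-z)^\perp}{2(T-t)}\Big|^2\Big)\rho_{z,T};
\end{equation}
see \cite[section 5]{Wa}. The limit of $\int_{\Gamma_t}\rho_{z,T}$ as $t\to T$ is the \emph{density} at $(z,T)$.

White's theorem \cite{Wh} provides $\delta_0>0$ with two properties, for a smooth compact flow on $[0,T)$ with $T\leq1$. If all densities at time $T$ are less than $1+\delta_0$, the flow extends smoothly to time $T$. If $\int_{\Gamma_s}\rho_{z,t}\leq1+\delta_0$ for all $z$ and all $a\leq s<t<T$, the second fundamental form obeys $|A|^2\leq c/(t-a)$.

\subsection{Generating functions}\label{sec_gf}

Let $n=2$, and let $\Gamma\subset U_\vep$ be Hamiltonian isotopic to $L$. By Sikorav's theorem \cite{Sik} (see also \cite{Vi}), there is a smooth function $S(x,\xi)$ on $L\times\BR^N$ with the following properties. Outside a compact set it equals a nondegenerate quadratic form $Q(\xi)$. Zero is a regular value of $\pl_\xi S$. The map $(x,\xi)\mapsto(x,\pl_xS)$ is a diffeomorphism from $\{\pl_\xi S=0\}$ onto $\Gamma$.

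We need to read off the angle from the Hessian of $S$. Call a symmetric matrix $B$ on $\BR^2\oplus\BR^N$ \emph{regular} if $(B_{\xi x}\ B_{\xi\xi})$ has rank $N$. Its quadratic form then generates a Lagrangian plane in $\BC^2$. Let $E$ be the projection onto $\BR^2$. The eigenvalues of $E+iB$ have non-negative real part, and they are nonzero by regularity. The sum $\Phi(B)$ of their arguments, taken in $[-\pi/2,\pi/2]$, is thus continuous in $B$.

If $B_{\xi\xi}$ is invertible, the plane is the graph of $C=B_{xx}-B_{x\xi}B_{\xi\xi}^{-1}B_{\xi x}$. Shears in $\xi$ deform $B$ to $C\oplus B_{\xi\xi}$ without changing $\det(E+iB)$. Hence
\[
\Phi(B)=\tr\arctan C+\tfrac\pi2(N-2\ind B_{\xi\xi}),
\]
where $\ind$ counts negative eigenvalues. By continuity, $\Phi(B)-N\pi/2$ is the Euclidean angle of the plane modulo $\pi$ for every regular $B$.

Apply this to the Hessian of $S$ in the product metric, along $\{\pl_\xi S=0\}$. It generates $T\Gamma$ in the horizontal--vertical splitting of $T^*L$, in which $(g,\Omega)$ is Euclidean up to $O(\vep)$. As $\Gamma$ is connected, there is a single integer $k_0$ such that
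\begin{equation}\label{vartheta}
\vartheta(B):=\Phi(B)-\tfrac\pi2(N-2k_0)
\end{equation}
differs from $\theta$ by $O(\vep)$ on these Hessians. Passing to the coordinate Hessian $D^2S$ in a standard chart moves the plane through linear symplectic maps which are $O(|x|)$-close to the identity. Therefore
\begin{equation}\label{gf_angle}
|\vartheta(D^2S)-\theta|\leq c\,(\vep+|x|)\qquad\text{on }\{\pl_\xi S=0\},
\end{equation}
with $c$ independent of $\Gamma$ and $S$.

\section{Inscribed Triangles}

In this section $n=2$ and $\zeta=e^{2\pi i/3}$. We begin with a lemma in finite dimensional Morse theory.

\begin{lem}\label{lem_morse}
Let $\Psi$ be a smooth function on $\BR^{2m}$ which differs from a quadratic form $\Psi_0$ of signature $(m,m)$ by a function with bounded gradient. Suppose that $D^2\Psi$ has at least $m$ positive eigenvalues at every critical point. Let $V,V'$ be $m$-dimensional linear subspaces on which $\Psi\leq0$. Then every critical point $p\in V$ with $\Psi(p)=0$ belongs to $V'$.
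\end{lem}
\begin{proof}
Choose an $m$-dimensional subspace $W$ on which $D^2\Psi(p)$ is positive definite. It is transverse to $V$. Let $D$ be a small closed ball about $p$ in $p+W$, so that $\Psi>0$ on $D\setminus\{p\}$ and $\Psi>2\delta>0$ on $\pl D$.

The critical set of $\Psi$ is compact. A $C^2$-small perturbation with compact support therefore gives a Morse function $\tilde\Psi$ with $|\tilde\Psi-\Psi|<\delta$, all of whose critical points have index at most $m$. The points whose upward gradient trajectories converge form finitely many manifolds of dimension at most $m$. After a small generic translation, the $(m-1)$-sphere $\pl D$ misses them.

Now move this sphere by the upward gradient flow of $\tilde\Psi$. It stays in $\{\Psi>0\}$, and $\tilde\Psi\to\infty$ along each trajectory. Outside a compact set we have $\ip{\nabla\Psi_0}{\nabla\tilde\Psi}\geq1$, so the sphere lies in $\{\Psi_0>0\}$ after a finite time. Attaching its track to $D$, we get a map $f$ from an $m$-ball to $\BR^{2m}$. It agrees with $D$ near the center, $\Psi\circ f>0$ away from the center, and $\Psi_0\circ f>0$ on the boundary.

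Write $\Psi_0=|a|^2-|b|^2$ in linear coordinates. Since $\Psi_0\leq0$ on $V$ and $V'$, these are graphs $a=Kb$ and $a=K'b$ with $\|K\|,\|K'\|\leq1$. For $s\in[0,1]$, the map $\big(a-((1-s)K+sK')b\big)\circ f$ has no zero on the boundary. For $s=0$ its only zero is the center, which is nondegenerate. So the degree is $\pm1$, and there is a zero for $s=1$. At that zero $\Psi\circ f\leq0$. Hence it is the center, and $p\in V'$.
\end{proof}

Let $Z(v_1,v_2,v_3)=(v_2,v_3,v_1)$. On $\BR^3$ this is a rotation by $2\pi/3$. Let $O$ be the rotation by $\pi/3$ with $O^2=Z$. We let both act on triples of vectors. For $\bx,\bx'\in(\BR^2)^3$, put
\begin{equation}\label{G}
G(\bx,\bx')=\frac1{2\sqrt3}\big(|\bx|^2+|\bx'|^2-4\ip{O\bx}{\bx'}\big).
\end{equation}
This form has signature $(6,6)$. The next lemma is where the number $\pi/3$ enters.

\begin{lem}\label{lem_index}
Let $\beta,\beta'>0$ with $\beta+\beta'=\pi/3$. For $j=1,2,3$, let $B_j,B_j'$ be regular matrices with $\vartheta(B_j)>-\beta$ and $\vartheta(B_j')<\beta'$. Then
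\[
\textstyle\big(\bigoplus_jB_j\big)\oplus\big(\bigoplus_j(-B_j')\big)+D^2G
\]
has at least $6+3N$ positive eigenvalues.
\end{lem}
\begin{proof}
Let $\nu$ denote the number of non-negative eigenvalues. The hypotheses are open, so we may subtract a small multiple of the identity, and it suffices to prove $\nu\geq6+3N$. This inequality passes to limits. We may thus assume that all six $\xi\xi$-blocks are invertible.

Let $C_1,\dots,C_6$ be the Schur complements of $B_1,B_2,B_3,-B_1',-B_2',-B_3'$. For $j\leq3$, put
\[
k_j=\ind(B_j)_{\xi\xi}-k_0,\quad k_{j+3}=k_0-\ind(B_j')_{\xi\xi},\quad\beta_j=\beta,\quad\beta_{j+3}=\beta' .
\]
By \eqref{vartheta}, the hypotheses say that $\tr\arctan C_j>\pi k_j-\beta_j$. In particular $k_j\leq1$. The $\xi\xi$-blocks contribute $3N-\sum k_j$ positive eigenvalues. It remains to show that
\begin{equation}\label{count}
\textstyle\nu\big(\bigoplus_jC_j+D^2G\big)\geq6+\sum_jk_j .
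\end{equation}

If $k_j<0$, add a large non-negative matrix of rank one to $C_j$ so that $\tr\arctan C_j>0$, and replace $k_j$ by $0$. The left side of \eqref{count} grows by at most one, and the right side by at least one. So we may assume that $k_j\in\{0,1\}$. After decreasing $C_j$ by a multiple of the identity, we may also assume that $\tr\arctan C_j=\pi k_j-\beta_j$.

If $C_j$ has eigenvalues $\tan\alpha_1,\tan\alpha_2$, then $M_j=\cos\beta_j-\sin\beta_j\,C_j$ has eigenvalues $(-1)^{k_j}(\cos\alpha_1/\cos\alpha_2)^{\pm1}$. Thus $\det M_j=1$, and $M=\bigoplus M_j$ has $2k$ negative eigenvalues, where $k=\sum k_j$. Rescale the $j$-th variable by $\sqrt{\sin\beta_j}$. The matrix in \eqref{count} becomes $M'-M$, where
\[
M'=\begin{pmatrix}a&-bO^T\\-bO&a\end{pmatrix},\qquad
\begin{aligned}
a&=\tfrac2{\sqrt3}\sin(\tfrac\pi3+\beta)=\tfrac2{\sqrt3}\sin(\tfrac\pi3+\beta'),\\
b&=\tfrac2{\sqrt3}\sqrt{\sin\beta\sin\beta'} .
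\end{aligned}
\]
Since $\beta+\beta'=\pi/3$, we have $a^2-b^2=1$. Hence $M'$ is positive definite, and both $M$ and $M'$ preserve the symplectic form
\[
\sum_{j\leq3}\dd x_j^1\wedge\dd x_j^2-\sum_{j\leq3}\dd x_j'^1\wedge\dd x_j'^2 .
\]
The twelve eigenvalues $\mu$ of $(M')^{-1}M$ are therefore real and symmetric under $\mu\mapsto1/\mu$, and $2k$ of them are negative. So at least $2k+(12-2k)/2=6+k$ of them satisfy $\mu\leq1$. This is \eqref{count}.
\end{proof}

\begin{prop}\label{prop_triangle}
Let $\Theta<\pi/3$. The following holds for all sufficiently small $\vep_1>0$. If $\Gamma\in\CL(\vep_1,\Theta)$, and if $z_1,z_2,z_3$ are points of $\Gamma\cap\{|x|<\vep_1\}$ in a standard chart with
\[
z_1+\zeta z_2+\zeta^2z_3=0 ,
\]
then $z_1=z_2=z_3$.
\end{prop}
\begin{proof}
Take $S$ as in section \ref{sec_gf}. Compose it in the $x$-variable with a fixed smooth $1$-Lipschitz map from $\BR^2$ into the coordinate disc which is the identity near $0$. Then $S$ is defined on $\BR^2\times\BR^N$. Let $x_0+iy_0$ be the centroid of the $z_j$, and replace $S$ by $S(x+x_0,\xi)-\ip{y_0}{x}$. This translates the centroid to the origin. Now $S-Q$ has bounded gradient, and $|\pl_xS|\leq c\vep_1$ wherever $\pl_\xi S=0$.

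On $\BR^{2m}$, with $m=6+3N$, consider
\[
\Psi(\bx,\bxi,\bx',\bxi')=\sum_{j=1}^3S(x_j,\xi_j)-\sum_{j=1}^3S(x_j',\xi_j')+G(\bx,\bx').
\]
It differs from a quadratic form of signature $(m,m)$ by a function with bounded gradient. Let $\bz$ and $\bz'$ be the triples of values of $x+i\pl_xS$ at the unprimed and the primed points. By \eqref{G}, a point is critical exactly when $\pl_\xi S$ vanishes at all six points and
\begin{equation}\label{crit}
\bz'=e^{-\pi i/3}O\bz .
\end{equation}
The imaginary parts of $\bz,\bz'$ are $O(\vep_1)$, so \eqref{crit} forces $|\bx|+|\bx'|\leq c\vep_1$. Thus all six points correspond to points of $\Gamma$, and \eqref{gf_angle} holds there with error $c\vep_1$. By Lemma \ref{lem_cal}, for small $\vep_1$ the values of $\vartheta(D^2S)$ lie in an interval $(-\beta,\beta')$ of length $\pi/3$ containing $0$. By Lemma \ref{lem_index}, $D^2\Psi$ has at least $m$ positive eigenvalues at every critical point.

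Let
\[
V=\{(\bx',\bxi')=(\bx,\bxi)\},\qquad V'=\{(\bx',\bxi')=(Z\bx,Z\bxi)\}.
\]
On both subspaces the terms with $S$ cancel, and
\[
\Psi=\tfrac1{\sqrt3}\big(|\bx|^2-2\ip{O\bx}{\bx}\big)\leq0,
\]
with equality when $x_1+x_2+x_3=0$.

Our triple has the form $\bz=(v,\zeta v,\zeta^2v)$, so $O\bz=e^{\pi i/3}\bz$. By \eqref{crit} it defines a critical point in $V$ at which $\Psi=0$. By Lemma \ref{lem_morse}, this point lies in $V'$. This means that $z_1=z_2=z_3$.
\end{proof}

\section{Regularity along the Flow}

\begin{prop}\label{prop_reg}
Let $n=2$ and $\Theta<\pi/3$, and let $\vep_1$ be sufficiently small. Suppose that a mean curvature flow satisfies $\Gamma_t\in\CL(\vep_1,\Theta)$ for $0\leq t<T\leq1$. Then $\Gamma_t$ converges smoothly to an embedded surface as $t\to T$.
\end{prop}
\begin{proof}
By White's theorem, it suffices to show that each nonzero density at time $T$ equals one. Fix a point $(z,T)$ of nonzero density.

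\emph{The blow-up is a union of planes.} This step follows Neves \cite{N07}. By Lemma \ref{lem_flow}, $(\pl_t-\Delta)\theta^2\leq c-2|\nabla\theta|^2$, and by \eqref{angle}, $|H|\leq|\nabla\theta|+c$. Using \eqref{mono} with $f=1$ and $f=\theta^2$, we get
\[
\int_0^T\!\!\int_{\Gamma_t}\Big(|\nabla\theta|^2+|H|^2+\frac{|(\,\cdot-z)^\perp|^2}{(T-t)^2}\Big)\rho_{z,T}<\infty .
\]
So there are $t_k\to T$ such that, on $\Sigma_k=(T-t_k)^{-1/2}(\Gamma_{t_k}-z)$, the quantities $\nabla\theta$, $H$ and the normal part of the position vector tend to zero in $L^2_{\mathrm{loc}}$. The area ratios are bounded by \eqref{mono}. By Allard's compactness theorem \cite{Al}, a subsequence converges to a stationary integral cone in $T_zM$, whose density is the density at $(z,T)$. The supports converge as well, by the monotonicity inequality for surfaces with $H\in L^2$ \cite[section 1]{Si93}.

By \cite{AA} the link of the cone is a finite geodesic net. So the cone is a finite sum of planar sectors, which are Lagrangian. Since $\cos\theta\geq1/4$, the orientation and the angle are continuous functions of the unoriented tangent plane. Hence the currents $f(\theta)[\Sigma_k]$ converge for every smooth $f$, and their boundaries tend to zero. It follows that the sectors with any given angle form a cycle. A Lagrangian plane in $\BC^2$ is determined by its angle and one of its lines. Thus each sector continues across its edges in the same plane and with the same multiplicity. The limit is therefore a sum $\sum m_aP_a$ of distinct Lagrangian planes with $m_a\geq1$.

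\emph{There is one plane, of multiplicity one.} Work in the standard chart at $\pr(z)$. The conclusion of Proposition \ref{prop_triangle} is invariant under translations and dilations, so it holds for $\Sigma_k$ on compact sets. For small $\vep_1$, the Euclidean angles of the $P_a$ lie in an interval of length less than $\pi/3$.

If two of the planes share a line, move the origin to another point of that line, and work near this point. Then any two of the remaining planes meet in the same subspace $W$, with $\dim W\leq1$. Let $P_1$ be one of them. Since $P_1\oplus\zeta P_1=\BC^2$, each $q$ determines unique $p_1,p_2\in P_1$ with $p_1+\zeta p_2+\zeta^2q=0$.

Suppose that $q$ lies on one of the planes, and that $p_1,p_2$ lie on no plane other than $P_1$. Choose $q_k\in\Sigma_k$ with $q_k\to q$. On the part of $\Sigma_k\times\Sigma_k$ in a small neighborhood of $(p_1,p_2)$, consider the map
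\[
(z_1,z_2)\mapsto z_1+\zeta z_2+\zeta^2q_k .
\]
By the convergence of the currents and of their supports, its degree over $0$ is $\pm m_1^2$ for large $k$. By Proposition \ref{prop_triangle}, its only possible zero is $(q_k,q_k)$. This zero is nondegenerate, because $\Sigma_k$ is embedded and Lagrangian. We conclude that
\begin{equation}\label{one}
m_1=1\quad\text{and}\quad q=p_1\in P_1 .
\end{equation}

Assume that there is a second plane $P_2$. If $p_1\in W$ for all $q\in P_2$, or if $p_2\in W$ for all $q\in P_2$, then $P_2=\zeta^{\pm1}P_1$ modulo the complex span of $W$. The angles of $P_1$ and $P_2$ would then differ by $\pm\pi/3$ modulo $\pi$, which is impossible. So \eqref{one} applies to a generic $q\in P_2$, a contradiction. Hence there is only one plane, and \eqref{one} with $q=0$ shows that its multiplicity is one.
\end{proof}

The next proposition holds in every dimension. Fix $t_*\in(0,1)$ so small that $e^{ct_*}\int_L\rho_{z,t}(\,\cdot\,,0)\leq1+\delta_0/2$ for all $z$ and all $t\leq t_*$, with $c$ as in \eqref{mono}.

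\begin{prop}\label{prop_smooth}
Let $0<t_0\leq t_*$. Let $\Gamma^k_t$, $0\leq t\leq t_0$, be smooth flows of compact, connected, exact, immersed Lagrangians with $\deg(\pr|_{\Gamma^k_t})=1$, with $\cos\theta\geq0$, and with uniformly bounded volume. If $\Gamma_0^k\subset U_{\vep_k}$ and $\vep_k\to0$, then for large $k$, $\Gamma^k_{t_0}$ is the graph of some $\dd u_k$, and $\dd u_k\to0$ smoothly.
\end{prop}
\begin{proof}
By Lemma \ref{lem_flow}(a), there are times $s_k\leq\vep_k$ at which $\int|P-\Pi|^2\to0$. Where $P$ is close to $\Pi$, the condition $\cos\theta\geq0$ forces the Jacobian of $\pr$ to be close to $+1$. Since $\pr$ has degree one, the volume measures of $\Gamma^k_{s_k}$ converge to that of $L$.

By \eqref{mono} and the choice of $t_*$, we get $\int_{\Gamma^k_s}\rho_{z,t}\leq1+\delta_0$ for $t_0/4\leq s<t\leq t_0$ and large $k$. White's theorem bounds the curvature on $[t_0/2,t_0]$, and interior estimates bound all its derivatives at time $t_0$. As $\Gamma^k_{t_0}\subset U_{c\vep_k}$, its tangent planes become horizontal. So $\pr$ is a covering of degree one, and $\Gamma^k_{t_0}$ is an exact graph. Interpolation gives the smooth convergence.
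\end{proof}

\section{A Family beyond the Threshold}\label{sec_family}

In this section we work in $\BC^2=T^*\BR^2$ and fix $\Theta'\in(\pi/3,2\pi/5)$. Let $(r,\phi)$ be the polar coordinates of $x\in\BR^2$.

\begin{lem}\label{lem_h}
There are $\gamma\in(0,\frac12)$ and a smooth function $h$ on $\BR^2$ such that
\begin{enumerate}
\item[(a)] $h=\frac13r^3\cos3\phi$ for $r\leq3$;
\item[(b)] $\nabla h\neq0$ and $\det D^2h<0$ for $r>0$;
\item[(c)] for large $r$, $h$ is homogeneous of degree $2-\gamma$, and $|\tr\arctan(sD^2h)|\leq\Theta'/2$ for all $s>0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h_0=\frac13x_1^2-x_2^2$ on $\{|\phi|\leq\pi/6\}$, and extend it by odd reflections to a $C^{1,1}$ function. Its Hessians on adjacent sectors have determinant $-\frac43$ and traces $\pm\frac43$, and they differ by a matrix of rank one. Every $B$ on the segment between them thus has $\det B=-\frac43$ and $|\tr B|\leq\frac43$. Hence, for all $s>0$,
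\[
\tan|\tr\arctan(sB)|=\frac{s|\tr B|}{1+s^2|\det B|}\leq\frac{|\tr B|}{2\sqrt{|\det B|}}\leq\tan\frac\pi6 .
\]
Average $h_0$ over small rotations, with a smooth symmetric decreasing weight. The result is a function $r^2f_*(\phi)$ with $f_*$ smooth, whose Hessian is everywhere close to these segments. So $r^{2-\gamma}f_*$ satisfies (b) and (c) for all small $\gamma\geq0$.

In the polar frame, the Hessian of $r^\alpha f(\phi)$ is
\[
r^{\alpha-2}\begin{pmatrix}\alpha(\alpha-1)f&(\alpha-1)f'\\(\alpha-1)f'&\alpha f+f''\end{pmatrix}.
\]
Its determinant is negative for $f=\frac13\cos3\phi$ and $2\leq\alpha\leq3$. The functions $f_*$ and $-(2f_*+f_*'')$ have the sign of $\cos3\phi$, and the zeros of $f_*$ are simple. So the determinant is also negative when $\alpha=2$ and $f$ is a convex combination of $f_*$ and $\frac13\cos3\phi$.

We obtain a smooth path $(\alpha_s,f_s)$ along which the determinant is negative, equal to $(3,\frac13\cos3\phi)$ for $s\leq1$ and to $(2-\gamma,f_*)$ for $s\geq2$. Set
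\[
h=\exp\Big(\int_0^{\log r}\alpha_{\delta s}\,\dd s\Big)f_{\delta\log r}(\phi).
\]
The variation of $(\alpha,f)$ changes the gradient and the Hessian by a relative error $O(\delta)$. A small $\delta>0$ therefore works.
\end{proof}

\begin{const}\label{const}
Fix a cutoff function $\psi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\eta>0$, put $\ell=|\log\eta|$ and $R=\eta^{-3/\gamma}$. Define $F^*=(X,Y):\BR^2\to T^*\BR^2$ by
\[
X=\eta x,\qquad Y=\nabla\big(\psi(r/R)\,h\big).
\]
Its image is the graph of the differential of a compactly supported function.

Regard $x,X,Y$ as complex numbers; this structure is unrelated to $J$. Then $Y=\bar x^2$ for $r\leq3$, and $y=\bar x^2$ is a local coordinate away from $0$. For $(s,\sigma)\in I^2=[0,1]^2$, let
\[
a(r)=1-\sigma+\sigma\exp\big(2\pi is\,\psi(1+\ell^5(r-1))\big),\qquad v=\tfrac23\re\big(a(r)x^3\big).
\]
Define $F^{s,\sigma}$ by replacing $X$ with $\eta\nabla_yv$ on $\{r\leq3\}$. Where $a$ is constant, this equals $\eta ax$. Thus $F^{s,\sigma}$ is a smooth Lagrangian map which agrees with $F^*$ for $r\geq1+\ell^{-5}$, and
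\begin{equation}\label{core}
F^{s,\sigma}(x)=\big(\eta(1-\sigma+\sigma e^{2\pi is})x,\ \bar x^2\big)\qquad\text{for }r\leq1 .
\end{equation}
It is an immersion, except at $x=0$ when $s=\sigma=\frac12$. Note that $F^{s,\sigma}=F^*$ if $s=0$ or $\sigma=0$.
\end{const}

\begin{lem}\label{lem_family}
For small $\eta$, the following hold.
\begin{enumerate}
\item[(a)] $|\theta|\leq\Theta'/2$ wherever $F^{s,\sigma}$ is an immersion, and $\theta=0$ for $r\leq1$.
\item[(b)] $F^{s,1}$ is an embedding for every $s$.
\item[(c)] On $\{r\geq\frac14\}$, $F^*$ satisfies $|\nabla^kA|\leq c_k\eta$ for all $k$. Its induced metric is everywhere at most $c|\dd x|^2$.
\end{enumerate}
\end{lem}
\begin{proof}
The surface \eqref{core} is special Lagrangian with $\theta=0$. On $\{1\leq r\leq2\}$ we have $D_yX=O(\eta\ell^{10})$, so $\theta$ is small. For $2\leq r\leq R$, $\theta=\tr\arctan(\eta^{-1}D^2h)$. This is $O(\eta)$ on compact sets by Lemma \ref{lem_h}(b), and it is controlled by Lemma \ref{lem_h}(c) for large $r$. For $r\geq R$ and $j\geq1$,
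\[
|D_X^jY|\leq c_j\eta^{-j}R^{1-\gamma-j}\leq c_j\eta^2 .
\]
This proves (a), and the curvature bounds for $r\geq R$. For $\frac14\leq r\leq R$, the image of $F^*$ is locally $X=\eta(\nabla h)^{-1}(Y)$. At infinity $(\nabla h)^{-1}$ is homogeneous of degree $1/(1-\gamma)<2$, so its derivatives of order at least two are bounded. Since $D^2h$ is bounded too, (c) follows.

For (b), note that $X$ is injective on $\{r\geq2\}$. Suppose that $F^{s,1}(x)=F^{s,1}(x')$ with $|x|\leq2$ and $x'\neq x$. As $|X(x)|\leq c\eta\ell^5<\eta R$, we have $|x'|<R$, and so $\nabla h(x)=\nabla h(x')$. The map $\nabla h$ is a proper local diffeomorphism of $\BR^2\setminus\{0\}$. By Lemma \ref{lem_h}(a) it is a double covering, and $x'=-x\neq0$. Since $X$ is odd, $\dd v=0$ at $x$. But $|a|=1$, so $v=\frac23r^3\cos(3\phi+\arg a(r))$, and $\pl_rv\neq0$ wherever $\pl_\phi v=0$. This is a contradiction.
\end{proof}

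So three sides of the square $I^2$ consist of embeddings. We show that on the fourth side, $s=1$, the flow quickly produces a graph. Let $t_1=\ell^{-2}$, and let $\Lambda$ be the maximum of $|A|$ for $F^{1,\sigma}$. It is attained in the region \eqref{core}, and is a fixed multiple of $\eta^{-2}$.

\begin{lem}\label{lem_untwist}
For small $\eta$ the following holds for all $\sigma$. Let $F_t=(X_t,Y_t)$, $0\leq t\leq t'\leq t_1$, be a Lagrangian mean curvature flow in $\BC^2$ with $F_0=F^{1,\sigma}$ and $|A|\leq3\Lambda$. Then $|A|\leq2\Lambda$. If $t'=t_1$, then $\det\dd X_{t_1}>0$ everywhere.
\end{lem}
\begin{proof}
Call a quantity \emph{negligible} if it is $O(\eta^j)$ for every $j$, and write $\tilde O$ for a bound up to a power of $\ell$. We have $|\nabla^kA|\leq c_k\Lambda^{k+1}$ initially, and hence for all $t$ by the standard derivative estimates. Let $[0,t'']\subset[0,t']$ be the maximal interval on which $|A|\leq1$ in $\{r\geq\frac14\}$. During this time, points of that region move by at most $2t_1$, and its metric changes by a factor close to one.

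\emph{The inner region.} The maximum principle gives $|\theta|\leq\pi$ everywhere, $|Y|\leq2$ on $\{r\leq1\}$, and $|Y|^2\leq\frac13$ on $\{r\leq\frac34\}$. Also $|Y|^2\geq\frac12$ on $\{r=1\}$. Since $(\pl_t-\Delta)|Y|^2\geq-4$ and $|\nabla|Y|^2|\leq2|Y|$, the function
\[
b=\pi\exp\big(\mu(|Y|^2-\tfrac12)+20\mu^2t\big),\qquad\mu=\ell^2/240,
\]
is a supersolution of the heat equation on $\{r\leq1\}$. There $\theta$ solves the heat equation and vanishes initially, so $|\theta|\leq b$. On $\{r\leq\frac34\}$ this gives $|\theta|\leq\pi e^{-\mu/12}$, which is negligible.

By interpolation with the polynomial bounds on $\nabla^kA$, the vector $H=J\nabla\theta$ and all its derivatives are negligible on $\{r\leq\frac12\}$. Integrating in time, we see that $F$, $\dd F$ and each $|\nabla^kA|$ change there by negligible amounts. In particular, $|A|\leq2\Lambda$ and $\det\dd X>0$ on $\{r\leq\frac12\}$.

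\emph{Curvature in the outer region.} On $\{r\geq\frac14\}$, the initial and boundary values of $|\nabla^kA|$ are $\tilde O(\eta)$. Apply the maximum principle inductively to
\[
(\pl_t-\Delta)|\nabla^kA|^2\leq c_k\sum_{i+j+l=k}|\nabla^iA||\nabla^jA||\nabla^lA||\nabla^kA| .
\]
It gives $|\nabla^kA|=\tilde O(\eta)$ throughout this region. Hence $t''=t'$, and the first assertion follows. Moreover, the induced metric in this region differs from that of $F^*$ by $\tilde O(\eta^2)$ in $C^1$. By Lemma \ref{lem_family}(c), it follows that $\Delta(\eta x)=O(\eta)$, where $\Delta$ is the Laplacian of the evolving metric.

\emph{The outer region at time $t_1$.} Initially $X-\eta x=\eta\nabla_yw$, where $w=\frac23\re((a-1)x^3)$. This function is bounded and supported in $\{1\leq r\leq1+\ell^{-5}\}$. Split $w$ by a fixed partition of unity into pieces with small support. Evolve each piece by the Euclidean heat equation in the coordinate $y$, cut it off at a fixed small distance from its initial support, and call the sum $w_t$. For $t\leq t_1$ the errors caused by the cutoff are $O(e^{-\ell^2/c})$, hence negligible. The heat kernel gives
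\[
|D_y^2w_{t_1}|\leq c\,t_1^{-2}\|w\|_{L^1}\leq c/\ell .
\]

On the support of $w_t$ the induced metric is $|\dd y|^2+\tilde O(\eta^2)$. Since $\pl_tX=\Delta X$, the bounded function $e=X_t-\eta x-\eta\nabla_yw_t$ satisfies $|(\pl_t-\Delta)e|\leq c\eta$ on $\{r\geq\frac14\}$. It vanishes initially and is negligible on the boundary. So $|e|\leq c\eta t_1$. The interior gradient estimate at scale $\sqrt{t_1}$ gives $|\nabla e|\leq c\eta/\ell$ on $\{r\geq\frac12\}$ at time $t_1$. With Lemma \ref{lem_family}(c), we conclude that $|\pl_xX_{t_1}-\eta\,\mathrm{Id}|\leq c\eta/\ell$ there. This proves the second assertion.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Convergence below the threshold}

We first treat smoothly small perturbations, in any dimension, by the method of Simon \cite{Si83}. An Einstein metric is real analytic \cite{DK}. By the \L ojasiewicz--Simon inequality \cite[Theorem 3]{Si83}, there is $\alpha\in(0,\frac12]$ with
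\begin{equation}\label{loj}
|\vol(\Gamma)-\vol(L)|^{1-\alpha}\leq c\,\|H\|_{L^2(\Gamma)}
\end{equation}
for all $\Gamma$ which are sufficiently $C^3$-close to $L$.

\begin{lem}\label{lem_loj}
Let $L$ be a Hamiltonian local minimizer, and fix $k$ and $\delta>0$. If $\dd u_0$ is small enough in $C^\infty$, the flow of its graph is for all time the graph of some $\dd u_t$ with $\|\dd u_t\|_{C^k}\leq\delta$. It converges smoothly to a minimal Lagrangian $L_\infty$. If $\kappa<\lambda_1$, then $L$ is a Hamiltonian local minimizer, and $L_\infty=L$.
\end{lem}
\begin{proof}
Increase $k$ and decrease $\delta$ so that both local minimality and \eqref{loj} hold for $\|\dd u\|_{C^k}\leq\delta$. As long as this bound holds, $E=\vol(\Gamma_t)-\vol(L)$ is non-negative and $E'=-\|H\|^2_{L^2}$. If $E$ vanishes, the flow is static from then on. Otherwise \eqref{loj} gives
\[
\|\pl_t\dd u_t\|_{L^2}\leq c\|H\|_{L^2}\leq-c\,(E^\alpha)' .
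\]
Hence $\|\dd u_t\|_{L^2}\leq\|\dd u_0\|_{L^2}+cE(0)^\alpha$.

For small $\dd u_0$, continuous dependence gives $\|\dd u_t\|_{C^k}\leq\delta/2$ on $[0,1]$. For $t\geq1$, parabolic estimates bound all higher norms, and interpolation with the $L^2$ bound again gives $\delta/2$. So the bound $\delta$ is never reached. The flow exists for all time and has finite length in $L^2$, and thus it converges smoothly. The limit is minimal, and $\vol(L_\infty)=\vol(L)$ by \eqref{loj}.

If $\kappa<\lambda_1$, the form \eqref{oh} is at least $\|\dd u\|^2_{W^{1,2}}/c$. The remainder in the second order expansion of the volume is at most $c\|\dd u\|_{C^1}\|\dd u\|_{W^{1,2}}^2$. So all nearby exact graphs other than $L$ have strictly larger volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}(i)]
Choose $\Theta_1\in(\Theta,\pi/3)$, and let $\vep_1$ be given by Proposition \ref{prop_reg} for $\Theta_1$. By Lemma \ref{lem_flow} there is $t_0\in(0,t_*]$ such that, for all small $\vep$, we have $\Gamma_t\in\CL(\vep_1,\Theta_1)$ as long as $t\leq t_0$ and the flow is smooth and embedded. By Proposition \ref{prop_reg}, it is smooth and embedded on all of $[0,t_0]$.

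By Lemma \ref{lem_cal} and Proposition \ref{prop_smooth}, $\Gamma_{t_0}$ is an exact graph which tends smoothly to $L$ as $\vep\to0$, uniformly in $\Gamma\in\CL(\vep,\Theta)$. Now apply Lemma \ref{lem_loj}.
\end{proof}

\subsection{Singularities above the threshold}

\begin{proof}[Proof of Theorem \ref{thm_main}(ii)]
We may assume that $\Theta<2\pi/5$ and that $\vep$ is small. Fix $\Theta'\in(\pi/3,\Theta)$, and fix $\eta$ as in section \ref{sec_family}. For small $\lambda>0$, define $F_\lambda^{s,\sigma}:L\to T^*L$ by $x\mapsto\lambda F^{s,\sigma}(x/(\lambda\eta))$ in a standard chart, and by the zero section elsewhere. For $(s,\sigma)\in\pl I^2$ these are exact Lagrangian immersions into $U_{c\lambda}$, with $\osc\theta\leq\Theta'+c\lambda$. By Lemma \ref{lem_flow}, we can choose $t_0\in(0,t_*]$ so that, for small $\lambda$, their flows keep $\osc\theta\leq\Theta$ up to time $t_0$.

Suppose that the flow of every member of $\CL(\vep,\Theta)$ is smooth on $[0,t_0]$. We shall reach a contradiction.

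\emph{The flows from $\pl I^2$ are smooth on $[0,t_0]$.} On the three sides other than $s=1$, Lemma \ref{lem_family}(b) gives an exact isotopy of embeddings which starts at an exact graph. These surfaces therefore belong to $\CL(\vep,\Theta)$.

For $s=1$, dilate $M$ by $1/\lambda$. The initial surfaces then have $|A|\leq\Lambda+o(1)$ as $\lambda\to0$, with uniform bounds on all derivatives. Suppose that, along a sequence $\lambda\to0$, the curvature reaches $3\Lambda$ by time $t_1$. Take a pointed limit at points where this first happens. It is a flow in $\BC^2$ with $|A|\leq3\Lambda$, which starts either from some $F^{1,\sigma}$ or from a horizontal plane. The first case contradicts Lemma \ref{lem_untwist}, and in the second the flow is static. So the flows exist up to time $t_1$. The same limit argument shows that the Jacobian of $\pr$ is positive at that time.

In the original scale, the flow of $F_\lambda^{1,\sigma}$ is thus an exact graph at time $\lambda^2t_1$. This graph belongs to $\CL(\vep,\Theta)$, so by assumption the flow continues to time $t_0$.

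By Lemma \ref{lem_cal} and Proposition \ref{prop_smooth}, for small $\lambda$ all these flows are graphs $C^1$-close to $L$ at time $t_0$. Attach them to the square. We obtain a family of maps $F:L\times D\to T^*L$ over the disc $D=I^2\cup(\pl I^2\times[0,t_0])$, continuous in the $C^1$ topology.

\emph{Counting branch points.} Let $j$ be the complex structure of the oriented Riemannian surface $L$. Define an almost complex structure $J'$ near $L$ by $g(J'\cdot,\cdot)=\re\Omega$. With $\dd$ the differential along $L$,
\[
\mathfrak s=\dd F-J'\circ\dd F\circ j
\]
is a section of the complex rank two bundle $\Hom_\BC(TL,F^*TM)$ over $L\times D$. At a zero of $\mathfrak s$, the pullback of $\re\Omega$ to $L$ is non-positive. As $\cos\theta>0$ at all immersed points, the only zero is the branch point $x=0$, $s=\sigma=\frac12$.

In the flat model, $(X,\bar Y)$ are holomorphic coordinates for $J'$. By \eqref{core}, near the branch point
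\[
\mathfrak s=2\big(\eta(1-\sigma+\sigma e^{2\pi is}),\ 2x\big)\dd x .
\]
This zero is nondegenerate. Hence, for small $\lambda$, the algebraic number of zeros of $\mathfrak s$ is $\pm1$.

On the other hand, parallel transport along the rays in the fibers preserves $J'$. It splits $F^*TM$ into the complex line bundles $f^*TL$ and $f^*NL$, where $f=\pr\circ F$. Accordingly $\mathfrak s=(\mathfrak s_1,\mathfrak s_2)$ is a section of a sum $E_1\oplus E_2$ of line bundles. The isomorphism $J:TL\to NL$ is $J'$-antilinear, and $f$ has degree one on $L$. So $E_2$ has degree $-2\chi(L)$ on $L$, and $c_1(E_2)$ is divisible by two.

Over $L\times\pl D$, the $TL$-component of $\dd F$ is an orientation preserving isomorphism. So $\mathfrak s_1$ does not vanish there, and it defines a relative class $c_1(E_1,\mathfrak s_1)$. The algebraic number of zeros of $\mathfrak s$ is then
\[
\big\langle c_1(E_1,\mathfrak s_1)\cup c_1(E_2),\,[L\times D,L\times\pl D]\big\rangle ,
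\]
which is even. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_torus}]
Lift the isotopy to the covering $\BC^2/\pi_1(L)=T^*L$. After a short time the flow is still embedded, and $\osc\theta<\pi/3$ by the strong maximum principle. Multiplication by an integer $m$ is a homothetic covering of $T^*L$ by itself. The preimage of our Lagrangian is Hamiltonian isotopic to $L$, has the same angle, and lies in $U_{c/m}$. Theorem \ref{thm_main}(i) applies to it for large $m$. The last statement is Theorem \ref{thm_main}(ii).
\end{proof}

\subsection{Arbitrary dimension and positive Einstein constant}

\begin{proof}[Proof of Theorem \ref{thm_all}]
Let $L$ be a Hamiltonian local minimizer. If $\|\dd u_0\|_{C^1}$ is small, the graph $\Gamma_0$ satisfies $e^{ct_*}\int_{\Gamma_0}\rho_{z,t}<1+\delta_0$ for all $z$ and all $t\leq t_*$. By \eqref{mono} and White's theorem, the flow is smooth on $[0,t_*]$. By Lemma \ref{lem_flow}(b), $\cos\theta\geq0$ up to a fixed time $t_0$. Proposition \ref{prop_smooth} and Lemma \ref{lem_loj} now give the stability.

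Conversely, suppose that $L$ is dynamically stable in $C^1$, and take $\delta$ small. The limit of the flow is minimal, so it is $C^3$-close to $L$ by elliptic regularity. By \eqref{loj} its volume is $\vol(L)$. Since the flow decreases the volume, $\vol(\Gamma_0)\geq\vol(L)$.
\end{proof}

We close by showing that for $\kappa>0$, non-negativity of \eqref{oh} does not imply dynamical stability.

\begin{eg}
Let $M$ be the quadric $\{\sum z_j^2=0\}\subset\mathbb{CP}^5$. For the Fubini--Study metric of holomorphic sectional curvature $4$, it has $\kappa=8$. Consider the map
\[
(\phi,w,e)\mapsto[\cos(\phi+iw):\sin(\phi+iw):ie],\qquad e\in S^3\subset\BR^4,
\]
which is invariant under $(\phi,e)\mapsto(\phi+\pi,-e)$. It pulls back $g$ and $\omega$ to
\[
\frac{\dd\phi^2+\dd w^2+|\dd e|^2}{2\cosh^2w}\qquad\text{and}\qquad-\dd\big(\tfrac12\tanh w\,\dd\phi\big).
\]
The Lagrangian $L=\{w=0\}=(S^1\times S^3)/\mathbb Z_2$ is orientable and totally geodesic. Its eigenvalues are $2(m^2+k(k+2))$ with $m+k$ even. So $\lambda_1=8=\kappa$, and \eqref{oh} is non-negative; compare \cite{MO}.

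The Lagrangians $\{w=a\cos2\phi\}$ are exact graphs over $L$, because $\tanh(a\cos2\phi)$ has mean zero. Their volume divided by $\vol(L)$ is
\[
\frac1{2\pi}\int_0^{2\pi}\frac{\sqrt{1+w'^2}}{\cosh^4w}\,\dd\phi=1-\frac38a^4+O(a^6).
\]
Thus $L$ is not a Hamiltonian local minimizer. By Theorem \ref{thm_all}, it is not dynamically stable.
\end{eg}

\end{document}
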